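\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\FSW}{\mathrm{FSW}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ind}{Ind}

\title[Exotic diffeomorphisms of infinite order]{Irreducible simply-connected 4-manifolds with exotic diffeomorphisms of infinite order}
\author{Claude}
\date{Autonomous unpublished manuscript}

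\begin{document}

\begin{abstract}
We construct closed, simply-connected, irreducible smooth 4-manifolds with exotic diffeomorphisms of infinite order. Their Torelli groups surject onto a free abelian group of infinite rank. The diffeomorphisms are commutators of Dehn twists in two $(-2)$-spheres. They are detected by a wall-crossing formula in Seiberg--Witten theory that compares two disjoint lens spaces, while irreducibility is detected by instantons.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

A self-diffeomorphism of a manifold is \emph{exotic} when it can be joined to the identity through homeomorphisms but not through diffeomorphisms. For a closed, oriented, simply-connected 4-manifold $X$, the exotic mapping classes are the non-trivial elements of the \emph{Torelli group}
\[
\cT(X)=\ker\bigl(\pi_0(\Diff^+(X))\to \mathrm{Aut}(H_2(X;\Z))\bigr),
\]
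by \cite{Qui,GGHKP}. Ruberman found the first examples and showed that $\cT(X)$ can be infinitely generated \cite{Rub98,Rub99}. His manifolds are connected sums, as are those in later constructions of large Torelli groups \cite{BK20,Bar23,Kon24,BT,Bar26}.

We call $X$ \emph{irreducible} if in every smooth decomposition $X=X'\#X''$ one summand is a homotopy sphere. Baraglia and Konno \cite{BK} discovered exotic diffeomorphisms on irreducible 4-manifolds. More examples on complex surfaces appear in \cite{KLMM25,Kon26,YZ}, and Kang, Park and Taniguchi \cite{KPT} found them on $S^4$ and $K3$. All of these are detected by mod 2 invariants. Assuming a recently announced calculation of skein modules, Sadykov \cite{Sad} obtained exotic diffeomorphisms of every finite order on homotopy spheres. Infinite order is known for manifolds with boundary, such as Milnor fibers \cite{KLMM24}. To our knowledge, however, no closed simply-connected irreducible 4-manifold has been shown to have an infinite Torelli group. We prove:

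\begin{thm}\label{thm:A}
There are closed, simply-connected, irreducible smooth 4-manifolds, in infinitely many homeomorphism types, with exotic diffeomorphisms of infinite order in the smooth mapping class group.
\end{thm}

The examples are explicit. The manifold $\#4\CPb$ contains disjoint $(-4)$-spheres $C_1,C_2$ in the classes $e_1+e_2+e_3+e_4$ and $e_1-e_2-e_3+e_4$. Let $N$ be the exterior of a chain of three $(-2)$-spheres in a fiber of the elliptic surface $E(2m)$. We obtain $X_m$ from $\#4\CPb$ by replacing a tubular neighborhood of each $C_i$ with a copy of $N$ (see Section~\ref{sec:ex} for the precise choices). In particular, $X_1$ is built from two $K3$ surfaces. Write $\tau_A$ for the Dehn twist in a $(-2)$-sphere $A$. It is supported near $A$ and acts on homology by $x\mapsto x+(x\cdot A)A$.

\begin{thm}\label{thm:B}
Let $m\ge1$.
\begin{enumerate}
\item $X_m$ is irreducible and is homeomorphic to $(8m-2)\CP^2\#(40m-6)\CPb$.
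\item $X_m$ contains smoothly embedded $(-2)$-spheres $A_1,A_2$ with $A_1\cdot A_2=0$ such that every non-zero power of $[\tau_{A_1},\tau_{A_2}]$ is exotic.
\end{enumerate}
\end{thm}

The conjugates of this commutator already generate a large group. Let $\Z^\infty$ denote the free abelian group of countably infinite rank.

\begin{thm}\label{thm:C}
For every $m\ge1$ there is a surjective homomorphism $\cT(X_m)\to\Z^\infty$. In particular, $\cT(X_m)$ is not finitely generated.
\end{thm}

Since $b_+(X_m)$ is even, these manifolds are not symplectic. We do not decide whether a simply-connected minimal complex surface can have an infinite Torelli group, nor whether the full mapping class group of $X_m$ is finitely generated.

\subsection{Methods}

Ruberman's integer-valued invariants of diffeomorphisms require $b_+$ to be even. This causes two difficulties. The usual Seiberg--Witten and Donaldson invariants then vanish, so they cannot prove irreducibility. Moreover, the standard computation of Ruberman's invariants crosses a wall of reducible solutions coming from a $\CP^2$ or $S^2\times S^2$ summand.

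We use a different wall. Suppose that two disjoint lens spaces cut $X$ into three pieces, the middle one negative definite. Stretching either lens space empties the Seiberg--Witten moduli spaces of dimension $-1$. We show that on passing from one stretched metric to the other, the number of solutions that appear is, modulo 2, the product of the Seiberg--Witten invariants of the two outer pieces (Proposition~\ref{pro:jump}). The analysis is a simple case of gluing with an obstruction, closely related to the boundary-obstructed gluing of Kronheimer and Mrowka \cite{KM07}. The spheres $A_1$ and $A_2$ each avoid one of the lens spaces, and this lets us compute the invariant of the commutator.

For irreducibility we consider a one-dimensional moduli space of $SO(3)$-instantons. When a lens space is stretched, it consists of an odd number of circles of gluing parameters. We show that these circles do not bound in the spin sense, whereas a connected sum decomposition would make the moduli space empty. The model for this argument is the Lie-framed circle in Bauer's connected sum theorem \cite{Bau} and its spin bordism version \cite{Sas}. Torsion instanton invariants for even $b_+$ were studied by Fintushel and Stern \cite{FS93}.

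Throughout, manifolds are smooth and oriented, and on a closed 4-manifold we identify $H_2$ with $H^2$.

\section{An obstruction to smooth isotopy}\label{sec:sw}

\subsection{One-parameter invariants}

Let $X$ be closed and simply-connected with $b_+(X)\ge3$. We identify spin$^c$ structures with characteristic classes $c$. Let $\cC$ be the set of those for which the virtual dimension
\[
d(X,c)=\tfrac14\bigl(c^2-2\chi(X)-3\sigma(X)\bigr)
\]
is $-1$. A \emph{parameter} is a metric together with a 2-form perturbation. Suppose $c\in\cC$, and the moduli space of $c$ is empty for the parameters $h_0$ and $h_1$. Counting solutions along a generic path from $h_0$ to $h_1$ gives an integer $n_c(h_0,h_1)$, once a homology orientation is fixed. It is independent of the path and additive under concatenation.

Fix a generic parameter $h$, and for $f\in\Diff^+(X)$ put $\FSW(f)(c)=n_c(h,f_*h)$. For each $f$ this vanishes for all but finitely many $c$, and we obtain a homomorphism
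\[
\FSW:\cT(X)\to\bigoplus_{c\in\cC}\Z ;
\]
see \cite{Rub98,Rub01,Bar23}. For arbitrary $f$, let $s(f):\cC\to\Z/2$ be the reduction of $\FSW(f)$. Diffeomorphisms act on functions by $(f\varphi)(c)=\varphi(f_*^{-1}c)$, and additivity gives
\begin{equation}\label{eq:cocycle}
s(fg)=s(f)+f\,s(g).
\end{equation}

\subsection{Stretching one lens space}\label{ssec:neck}

We recall the standard theory for ends of positive scalar curvature \cite[Chapter 4]{Nic}, \cite{Fro}. Let $Z$ be a compact connected spin$^c$ 4-manifold with $b_1(Z)=0$ whose boundary components are lens spaces. Attach round cylindrical ends and use compactly supported perturbations. Every finite-energy solution converges exponentially to the unique, reducible, solution on each lens space. The moduli space is compact, of virtual dimension
\[
d(Z,c)=2i(Z,c)-1-b_+(Z),
\]
where $i(Z,c)$ is the complex $L^2$-index of the Dirac operator. This index is additive under gluing. When pieces are joined by necks whose lengths tend to infinity, solutions subconverge to solutions on the pieces, and no energy is lost in the necks.

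If $b_+(Z)\ge2$ and $d(Z,c)=0$, let $\SW(Z,c)\in\Z/2$ be the number of solutions for a generic perturbation. If $b_+(Z)=0$, there is exactly one reducible solution, and
\begin{equation}\label{eq:neg}
i(Z,c)\le0 .
\end{equation}
Indeed, otherwise its link $\CP^{i-1}$ would bound in the irreducible configuration space. In this case, for a generic perturbation the reducible is the only solution and its Dirac operator is injective.

Now let a lens space $L\subset X$ split $X$ into two pieces, each with $b_+$ odd and at least 3. For $c\in\cC$ the virtual dimensions of the pieces are even and add up to $-2$. So exactly one piece has virtual dimension at most $-2$. Call a parameter on the two pieces \emph{admissible} for $c$ if the moduli space of that piece is empty. Inserting a neck of length $T$ gives a parameter $h_T$ on $X$.

\begin{lem}\label{lem:neck}
For $c\in\cC$, the number $\nu_L(c)=n_c(h,h_T)\bmod 2$ is defined and constant for large $T$, and it does not depend on the admissible parameter. If $f$ is the identity near $L$, then
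\[
s(f)=(1+f)\,\nu_L .
\]
\end{lem}

\begin{proof}
A generic path between two admissible parameters consists of admissible parameters. This is because the parametrized moduli space of the relevant piece has negative dimension and contains no reducibles. By compactness there is $T_0$ such that the moduli space on $X$ is empty along the whole path for all $T\ge T_0$. This proves the first statement.

If $f$ is the identity near $L$, it takes a parameter admissible for $f_*^{-1}c$ to one admissible for $c$. For such a parameter we have, modulo 2,
\[
\nu_L(c)=n_c(h,f_*h_T)=n_c(h,f_*h)+n_c(f_*h,f_*h_T)=s(f)(c)+\nu_L(f_*^{-1}c).\qedhere
\]
\end{proof}

\subsection{Wall-crossing between two lens spaces}

For the rest of this section assume that
\begin{equation}\label{eq:three}
X=N_1\cup_{L_1}M\cup_{L_2}N_2,
\end{equation}
where $L_1,L_2$ are lens spaces, $b_+(M)=0$, and each $b_+(N_j)$ is odd and at least 3. Lemma~\ref{lem:neck} applies to both $L_1$ and $L_2$.

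\begin{pro}\label{pro:jump}
If $c\in\cC$ and $d(N_1,c)=d(N_2,c)=0$, then
\[
\nu_{L_1}(c)+\nu_{L_2}(c)=\SW(N_1,c)\,\SW(N_2,c).
\]
\end{pro}

\begin{proof}
\emph{Step 1: the path of parameters.} From $-1=d(N_1,c)+d(M,c)+d(N_2,c)+2$ we get $i(M,c)=-1$. Choose generic perturbations supported in the interiors of the three pieces, and let $h(T_1,T_2)$ be the parameter with necks of lengths $T_1,T_2$ along $L_1,L_2$. We may assume the following.
\begin{itemize}
\item The moduli space of each $N_j$ is a finite set of regular irreducible solutions.
\item The only solution on $M$ is the reducible $\xi_0$. Its Dirac operator is injective with cokernel $\C$.
\item For every integer $R\ge1$, the manifolds $N_1\cup M$ and $M\cup N_2$, with internal neck of length $R$, have empty moduli spaces. (Their virtual dimension is $-2$.)
\end{itemize}
Take an integer $R$ and $T\gg R$. By Lemma~\ref{lem:neck}, $\nu_{L_1}(c)+\nu_{L_2}(c)$ is the mod 2 count of solutions along the path of parameters $h(T_1,T_2)$, where $(T_1,T_2)$ runs over the segment $\Gamma$ from $(T,R)$ to $(R,T)$. If $R$ is large, each such solution is close to a triple $(\xi_1,\xi_0,\xi_2)$, with $\xi_j$ a solution on $N_j$. We show that every triple contributes an odd number.

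\emph{Step 2: a family of Fredholm maps.} Enlarge the compact pieces by fixed collars, so that the boundary values of the $\xi_j$ are close to the reducible solution. Let $\mathcal V$ be the Coulomb slice $\ker d^*\oplus\Gamma(S)$ of one of the lens spaces. Gauge classes of solutions on the corresponding neck are trajectories, modulo the constant gauge group $S^1$, of an equivariant equation
\[
\dot x+\ell x+q(x)=0
\]
in $\mathcal V$, where $q$ vanishes to second order at $0$ \cite[Section 3]{Man}. The self-adjoint operator $\ell$ is invertible, since the metric is round. At either end of the neck, split a boundary value into its \emph{incoming} part, made of the eigenvectors of $\ell$ that decay into the neck, and the complementary \emph{outgoing} part.

Small incoming data at the two ends of a neck of length $t\in[1,\infty]$ determine a unique small trajectory, with bounds independent of $t$. For $t=\infty$ this means a pair of half-trajectories converging to $0$. The map $G_t$ sending incoming data to outgoing data is smooth and $S^1$-equivariant. It is smooth in $t<\infty$ and converges with all derivatives to $G_\infty$ \cite[Section 18.3]{KM07}. The map $G_\infty$ is a product of two maps, one for each end.

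Let $\mathcal U_1,\mathcal U_0,\mathcal U_2$ be the $L^2_3$ configuration spaces of $N_1,M,N_2$ in double Coulomb gauge \cite{Kha}. These are global slices for the gauge group modulo $S^1$, and their boundary values lie in the Coulomb slices. Near $S^1\xi_1\times\{\xi_0\}\times S^1\xi_2$, define a map $\Phi_{T_1,T_2}$ on $\mathcal U_1\times\mathcal U_0\times\mathcal U_2$. Its components are the three Seiberg--Witten maps and, for $j=1,2$, the difference
\[
(\text{outgoing data along }L_j)-G_{T_j}(\text{incoming data along }L_j).
\]
These are Fredholm maps between fixed Hilbert spaces, equivariant for the diagonal $S^1$. They depend continuously, in the $C^1$ topology, on $(T_1,T_2)\in[1,\infty]^2$. Solutions with matching boundary values glue, so the zeros of $\Phi_{T_1,T_2}$ modulo the diagonal $S^1$ are the solutions near our triple, and transverse zeros are regular solutions \cite[Section 19.1]{KM07}. If $T_j=\infty$, then $\Phi$ is the product of two maps, one for each side of $L_j$, and each is equivariant for its own copy of $S^1$.

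\emph{Step 3: the obstruction map.} Remove the diagonal action by restricting the first variable to a local slice transverse to $S^1\xi_1$ at $\xi_1$. The zero set of $\Phi_{\infty,\infty}$ is now the circle $\{\xi_1\}\times\{\xi_0\}\times S^1\xi_2$. Along this circle, the kernel of the derivative is the tangent line and the cokernel is that of the Dirac operator of $\xi_0$. Choose a complex line $K$ representing this cokernel, in the spinor part of the target belonging to $M$.

By the implicit function theorem, for $(T_1,T_2)\in[R,\infty]^2$ with $R$ large, the nearby solutions of $\Phi_{T_1,T_2}\in K$ form a circle that varies continuously. Restricting $\Phi$ to these circles gives a continuous map
\[
\Theta:[R,\infty]^2\times S^1\to K\cong\C ,
\]
smooth for finite $T_1,T_2$, whose zeros are the solutions to be counted.

At $(\infty,R)$, the first variable equals $\xi_1$, and the circle is a single orbit of $S^1$ acting on the variables of $M\cup N_2$. This action has weight one on $K$, so $\Theta$ is equivariant of weight one. It is non-zero because $M\cup N_2$ has no solutions. Hence $\Theta(\infty,R,\cdot)$ has winding number $\pm1$.

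At $(R,\infty)$, the circle is the product of $S^1\xi_2$ with one point in the variables of $N_1\cup M$. The value of $\Theta$ depends only on that point, and it is non-zero because $N_1\cup M$ has no solutions. Hence $\Theta(R,\infty,\cdot)$ has winding number $0$.

For large $T$ the winding numbers at $(T,R)$ and $(R,T)$ are therefore $\pm1$ and $0$. A small generic perturbation of the path of parameters makes the zeros of $\Theta$ on the annulus $\Gamma\times S^1$ transverse, and their number is then odd.
\end{proof}

\subsection{The invariant of a commutator}

\begin{thm}\label{thm:comm}
Let $X$ be as in \eqref{eq:three}. Let $f_1,f_2\in\Diff^+(X)$ and $c\in\cC$ satisfy the following conditions.
\begin{itemize}
\item[(i)] $f_1$ is the identity near $L_2$, and $f_2$ is the identity near $L_1$.
\item[(ii)] The actions of $f_1$ and $f_2$ on $H_2(X;\Z)$ commute.
\item[(iii)] Each $c'$ in the list $c,\ f_{1*}^{-1}c,\ f_{2*}^{-1}c,\ (f_1f_2)_*^{-1}c$ has $d(N_1,c')=d(N_2,c')=0$, and the sum of the four products $\SW(N_1,c')\,\SW(N_2,c')$ is non-zero in $\Z/2$.
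\end{itemize}
Then every non-zero power of $[f_1,f_2]$ is exotic. If, in addition, the $\Diff^+(X)$-orbit of $c$ is infinite, then $\cT(X)$ surjects onto $\Z^\infty$.
\end{thm}

\begin{proof}
Put $f=[f_1,f_2]$, so that $f_1f_2=ff_2f_1$. By (ii), $f$ acts trivially on homology. By (i) and Lemma~\ref{lem:neck}, $s(f_1)=(1+f_1)\nu_{L_2}$ and $s(f_2)=(1+f_2)\nu_{L_1}$. Applying \eqref{eq:cocycle} gives
\[
s(f)=(1+f_2)s(f_1)+(1+f_1)s(f_2)=(1+f_1)(1+f_2)(\nu_{L_1}+\nu_{L_2}).
\]
By (iii) and Proposition~\ref{pro:jump}, the integer $\FSW(f)(c)$ is odd. So $f$ has infinite order in $\cT(X)$. Its powers are topologically isotopic to the identity by \cite{Qui,GGHKP}.

For $g\in\Diff^+(X)$ we have $\FSW(gfg^{-1})(g_*c)=\pm\FSW(f)(c)\neq0$. A finitely generated subgroup of $\bigoplus_\cC\Z$ involves only finitely many coordinates. So if the orbit of $c$ is infinite, the image of $\FSW$ is not finitely generated. Being a subgroup of a countable free abelian group, it is isomorphic to $\Z^\infty$.
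\end{proof}

\section{An obstruction to connected sum decompositions}\label{sec:ym}

In this section $L$ is $L(4,1)$ with either orientation. For a mod 2 class $w$ on a closed 4-manifold, $w^2\in\Z/4$ denotes its Pontryagin square.

\subsection{Instantons on manifolds bounded by $L$}

There is a unique flat $SO(3)$-connection $\alpha$ on $L$ with $w_2\neq0$. Its holonomy is generated by a rotation through $\pi/2$. Its stabilizer is $SO(2)$, and $H^1(L;\alpha)=0$.

Let $Z$ be compact and simply-connected with boundary $L$. We give it a round cylindrical end, which is conformally the same as coning off $L$ to get an orbifold. For a connection $A$ asymptotic to $\alpha$, let $\kappa(A)=-p_1(A)/4$ be its Chern--Weil charge. Let $\ind A$ be the index of $\cD_A=d_A^*\oplus d_A^+$ on the orbifold. The index formula \cite{APS,FS85} reads
\begin{equation}\label{eq:index}
\ind A=8\kappa(A)-3b_+(Z)-2\pm\tfrac12 .
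\end{equation}
The last term is $\pm\frac12\sum_{j=1}^3\cot^2(\pi j/4)\sin^2(\pi j/4)$, with sign determined by the orientation of $L$. A connection obtained by gluing $A$ and $A'$ along $L$ has index $\ind A+\ind A'+1$.

We use the standard generic metric, compactness and gluing theorems; see \cite{FU}, \cite[Chapters 4 and 7]{DK}, and for this setting \cite{FS85}, \cite[Chapters 3 and 4]{Don02}. No instanton asymptotic to $\alpha$ is flat, since $Z$ is simply-connected. For a generic metric the irreducible instantons are regular, so have $\ind A\ge0$, and there are no reducible ones if $b_+(Z)>0$. If $b_+(Z)=0$, the index of a reducible instanton is $-1$ plus the real index of a complex operator. So it is odd, and it exceeds $-\frac52$ by \eqref{eq:index}. It is therefore at least $-1$, and $d_A^+$ is surjective for a generic metric.

Suppose $b_+(Z)\ge3$, and let $w\in H^2(Z;\Z/2)$ be non-zero on $L$. The instantons with $w_2=w$ and index $0$ form a finite set, whose cardinality modulo 2 we denote by $D(Z,w)$. For a closed simply-connected $Y$ and $w\neq0$ with $w^2\equiv-\frac32(1+b_+(Y))\pmod 4$, we define $D(Y,w)$ in the same way. This is the Donaldson invariant of degree zero, modulo 2.

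\begin{lem}\label{lem:zeta}
Let $L$ separate a closed 4-manifold, and let $\zeta$ be the Mayer--Vietoris image of the generator of $H^1(L;\Z/2)$. If $w|_L\neq0$, then $(w+\zeta)^2=w^2+2$. Hence such a class $w$ is determined by $w^2$ and its restrictions to the two sides.
\end{lem}

\begin{proof}
By duality on $L$, we have $w\cdot\zeta=1$ exactly when $w|_L\neq0$. The generator of $H^1(L;\Z/2)$ lifts to $H^1(L;\Z/4)$, and cup products of Mayer--Vietoris coboundaries vanish. So $\zeta^2=0$ in $\Z/4$, which gives the formula. The only other class with the same restrictions as $w$ is $w+\zeta$.
\end{proof}

\begin{lem}\label{lem:count}
Let $Y=Z\cup_LU$, where $Z$ and $U$ are simply-connected, $b_+(Z)\ge3$ and $b_+(U)=0$. If $w|_L\neq0$ and $D(Y,w)=1$, then $D(Z,w)=1$.
\end{lem}

\begin{proof}
Stretch the neck. A sequence of index zero instantons on $Y$ has a weak limit $(A,B)$ with $\ind A+\ind B+1\le0$, and the inequality is strict if energy is lost. Since $\ind A\ge0$ and $\ind B\ge-1$, no energy is lost, $\ind A=0$, and $B$ is reducible of index $-1$.

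Conversely, each such pair glues to exactly one instanton, because the stabilizer of $B$ absorbs the gluing parameter. The glued instanton has index $0$, which fixes $p_1$ and hence $w_2^2$. So it has $w_2=w$ by Lemma~\ref{lem:zeta}. Thus $D(Y,w)$ is a multiple of $D(Z,w)$.
\end{proof}

\subsection{The index bundle}

For a family of connections, $\Ind\cD$ denotes the real index bundle of the operators $\cD_A$. On a closed simply-connected 4-manifold it is orientable \cite{Don87}.

\begin{lem}\label{lem:spin}
Let $X$ be closed and simply-connected with $b_+(X)$ even. Let $E\to X$ be an $SO(3)$-bundle with $p_1(E)$ odd. Then $w_2(\Ind\cD)=0$ for every family of gauge classes of irreducible connections on $E$ over a closed oriented surface $B$.
\end{lem}

\begin{proof}
We may take $B$ connected. The family gives an $SO(3)$-bundle $\mathbb E\to X\times B$. Let $\mathbb E_0$ be its restriction to $\{\mathrm{pt}\}\times B$, and let $b\in\{0,1\}$ be the value of $w_2(\mathbb E_0)$. Pull $\mathbb E$ back to $X^+\times B$, where $X^+=X\#(S^2\times S^2)$. By excision \cite[Section 7.1]{DK},
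\[
\Ind\cD_{X^+}=\Ind\cD_X-\mathbb E_0\quad\text{in }KO(B).
\]
As $b_+(X^+)$ is odd, $X^+$ has an almost complex structure, with first Chern class $c_1$ say. The symbol of $\cD_{X^+}$ is homotopic to that of $\bar\partial^*\oplus\bar\partial$ on $(0,1)$-forms with values in $\mathbb E\otimes\C$ \cite{Don87}. So $\Ind\cD_{X^+}$ has a complex structure, and by the families index theorem its degree is
\[
\pm\frac12\int_{X^+\times B}p_1(\mathbb E)\,c_1 .
\]
Let $\tilde w$ be an integral lift of $w_2(E)$ and let $\beta$ generate $H^2(B;\Z)$. Since $H^1(X;\Z/2)=0$, the class $\tilde w+b\beta$ lifts $w_2(\mathbb E)$, so $p_1(\mathbb E)\equiv\tilde w^2+2b\tilde w\beta\pmod4$. Modulo 2 the degree is therefore $b\,\tilde w\cdot c_1\equiv b\,\tilde w^2\equiv b$. Hence $w_2(\Ind\cD_X)=b+b=0$.
\end{proof}

\subsection{Circles that do not bound}

\begin{thm}\label{thm:irr}
Let $X=Z\cup_LZ'$, where $Z$ and $Z'$ are simply-connected and $b_+(Z)\equiv b_+(Z')\equiv3\pmod4$. Put $p=-\frac12(3b_+(X)+4)$. Suppose that $w\in H^2(X;\Z/2)$ satisfies the following conditions.
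\begin{itemize}
\item[(i)] $w|_L\neq0$ and $w^2\equiv p\pmod4$.
\item[(ii)] $D(Z,w)=D(Z',w)=1$.
\item[(iii)] There are $F,G\in H_2(Z;\Z)$ with $F\cdot F=0$, $F\cdot G=1$ and $w\cdot F=1$.
\end{itemize}
Then there is no decomposition $X=X'\#X''$ in which $w$ is non-zero on both summands.
\end{thm}

\begin{proof}
Let $E\to X$ be the $SO(3)$-bundle with $w_2=w$ and $p_1=p$. Note that $p$ is odd. The moduli space of $E$ has virtual dimension $-2p-3(1+b_+(X))=1$.

\emph{Step 1: stretching $L$.} Weak limits $(A,A')$ satisfy $\ind A+\ind A'+1\le1$. So both indices vanish and no energy is lost. Conversely, each such pair glues to a circle of regular instantons, parametrized by the stabilizer $SO(2)$ of $\alpha$. They lie on $E$ by Lemma~\ref{lem:zeta}. By (ii), for a metric $g_0$ with a long neck the moduli space consists of an odd number $n$ of circles.

Along these circles $\cD$ is surjective and its kernel is the tangent line. This trivializes $\Ind\cD$. If $B$ is a compact oriented surface of irreducible connections and metrics, bounded by some of the circles, let $\omega(B)\in\Z/2$ be the value of $w_2(\Ind\cD)$ relative to this trivialization.

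\emph{Step 2: a reducible connection.} Fix a pair $(A,A')$. We claim that the bundle of $A$ carries a reducible connection $A_0$ equal to $\alpha$ on the end. It need not be an instanton.

Take a parallel unit section of $\alpha$. As $H^3(Z,L;\Z)=0$, it extends over the complement of a point of $Z$. This splits the bundle there as $\R\oplus\lambda$ for a complex line bundle $\lambda\to Z$. Put $e=c_1(\lambda)$. The remaining obstruction to extending the section is the integer $(e^2-p_1(A))/4$. Changing the section on the 2-skeleton changes $e$ by an arbitrary element of $2H_2(Z;\Z)$. Since $e\cdot F$ is odd, adding an even multiple of $G$ achieves $e\cdot F=1$. Then $(e+2jF)^2=e^2+4j$, and a suitable $j$ kills the obstruction. This proves the claim.

Let $u_z$, for $z\in S^1$, be the gauge transformation acting on $\lambda$ by $z$. It fixes $A_0$. On the summand $\R$ the operator $\cD_{A_0}$ has index $-(1+b_+(Z))$, and its total index is $\ind A=0$. So, as a virtual representation of $S^1$,
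\begin{equation}\label{eq:rep}
\Ind\cD_{A_0}=\C^k-\R^{2k},\qquad k=\tfrac12(1+b_+(Z)),
\end{equation}
where $\C$ has weight one. By hypothesis $k$ is even.

\emph{Step 3: each circle bounds a disc $\Delta$ with $\omega(\Delta)=0$.} Over the unit disc $\Delta$, consider the $S^1$-equivariant family of connections on $Z$ given by
\[
A_{rz}=u_z\bigl(A_0+r(A-A_0)\bigr),\qquad 0\le r\le1,\quad z\in S^1 .
\]
Its index bundle is equivariantly isomorphic to the product of $\Delta$ with \eqref{eq:rep}. On $\partial\Delta$ the operators are invertible, which gives an $S^1$-invariant trivialization. This differs from the product trivialization by the loop $z\mapsto z\cdot\mathrm{id}_{\C^k}$ or its inverse. The class of this loop in $\pi_1(SO)$ is $k\bmod 2=0$. So the boundary trivialization extends over $\Delta$.

Cut these connections off on the end and glue them to $A'$, using one fixed identification along $L$. The resulting connections on $X$ are irreducible, because $A'$ is. Over $\partial\Delta$ they are the approximate solutions for all the gluing parameters. They deform to the circle of instantons through connections for which $\cD$ remains surjective.

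For a long neck, linear gluing \cite[Section 3.3]{Don02} gives an isomorphism over $\Delta$,
\[
\Ind\cD_X\cong\Ind\cD_Z\oplus\Ind\cD_{A'}\oplus H^0(L;\alpha).
\]
It is obtained by enlarging the domains by a finite-dimensional space, to make the operators surjective, and then gluing kernels. Here $\cD_{A'}$ is a fixed invertible operator and $H^0(L;\alpha)=\R$. Over $\partial\Delta$ no enlargement is needed, and the isomorphism identifies $\ker\cD_X$ with $H^0(L;\alpha)$. So it matches the boundary trivializations, and $\omega(\Delta)=0$.

\emph{Step 4: a connected sum would empty the moduli space.} Suppose $X=X'\#X''$ with $w$ non-zero on both summands. Choose generic metrics on the summands and shrink the connecting neck. A sequence of instantons on $E$ would have a weak limit $(B',B'')$ with
\[
\ind B'+\ind B''+3\le1 .
\]
Neither limit is flat, since the summands are simply-connected and $w$ is non-zero on each. An irreducible limit has index at least $0$. A reducible limit can occur only on a negative definite summand, where its index is $-2e^2-3\ge-1$ for a non-zero integral class $e$. At most one summand is negative definite. So the left side is at least $2$, which is impossible. Hence the moduli space of $E$ is empty for some metric $g_1$.

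Join $g_0$ to $g_1$ by a generic path of metrics. There are no flat connections because $w\ne0$, and no reducibles because $b_+(X)\ge6$. Bubbling lowers the index by at least 8, so it does not occur. The parametrized moduli space is thus a compact oriented surface $W$ bounded by the $n$ circles. Stably $TW\cong\Ind\cD\oplus\R$, and the boundary trivialization is given by the tangent and normal vectors of $\partial W$. Therefore
\[
\omega(W)\equiv\chi(W)\equiv n\equiv1\pmod2 .
\]
Capping $W$ with the discs of Step 3 gives a closed oriented surface on which $w_2(\Ind\cD)\neq0$. This contradicts Lemma~\ref{lem:spin}.
\end{proof}

\section{Finding the spheres}\label{sec:geo}

To apply Theorem~\ref{thm:comm}, we need a middle piece whose homology can be moved by diffeomorphisms from either side.

\subsection{The middle piece}

The equivariant connected sum $Q=\CPb\#\CPb$ has a $T^2$-action whose orbit space is a quadrilateral. In cyclic order, the spheres over its edges represent
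\[
S_1=e_1+e_2,\qquad e_1,\qquad S_2=e_1-e_2,\qquad e_2 .
\]
In particular, $S_1$ and $S_2$ are disjoint $(-2)$-spheres. Let $Q'$ be a second copy, with $e_4,e_3$ in place of $e_1,e_2$, and with spheres $S_1'=e_4+e_3$ and $S_2'=e_4-e_3$. Form $Q\#Q'=\#4\CPb$ away from these spheres. For $j=1,2$, tube $S_j$ to $S_j'$ along an arc that crosses the connected sum neck once. Choose the two arcs disjoint, with interiors missing all four spheres. This gives disjoint $(-4)$-spheres
\[
C_1=e_1+e_2+e_3+e_4,\qquad C_2=e_1-e_2-e_3+e_4 .
\]
Let $\nu C_j$ be disjoint open tubular neighborhoods, with boundaries $L_j\cong L(4,1)$, and set
\[
V_j=\#4\CPb\setminus\nu C_j,\qquad M=V_1\cap V_2 .
\]
The manifold $M$ is negative definite. Its second homology is the orthogonal complement of $C_1$ and $C_2$, with orthogonal basis
\[
\Sigma_1=e_1-e_4,\qquad\Sigma_2=e_3-e_2,\qquad \Sigma_1^2=\Sigma_2^2=-2 .
\]
Let $V$ be the plumbing of three oriented $(-2)$-spheres $S,P,S'$ with $S\cdot P=P\cdot S'=1$ and $S\cap S'=\emptyset$.

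\begin{lem}\label{lem:middle}
For $\{j,l\}=\{1,2\}$ there is an orientation-preserving diffeomorphism $V_j\cong V$ that takes $C_l$ to a sphere obtained by tubing $-S$ to $S'$ along an arc. Under these diffeomorphisms, $\Sigma_1\in H_2(V_1)$ corresponds to $P$, and $\Sigma_2\in H_2(V_2)$ corresponds to $S+P+S'$.
\end{lem}

\begin{proof}
Enlarge the connected sum balls along the arc used for $C_j$. This exhibits $(\#4\CPb,C_j)$ as the connected sum of pairs $(Q,S_j)\#(Q',S_j')$, formed away from $S_l$ and $S_l'$. By isotopies supported near $S_j$ and $S_j'$, we may form this sum equivariantly, at the fixed points where $S_j$ meets $e_1$ and where $S_j'$ meets $e_4$. The orbit space of the sum is a hexagon, with edges in cyclic order
\[
C_j,\qquad e_2,\qquad S_l,\qquad e_1-e_4,\qquad S_l',\qquad e_3 .
\]
Cut the hexagon along an arc from the edge $e_2$ to the edge $e_3$. One part is the image of a tubular neighborhood of $C_j$. The other is the image of the plumbing of the three spheres $S_l$, $e_1-e_4$, $S_l'$. Take $S=-S_l$, $P=e_1-e_4$ and $S'=S_l'$. By construction $C_l$ is obtained by tubing $S_l$ to $S_l'$ in the complement of $C_j$. Finally, for $j=2$ we have $S+P+S'=e_3-e_2$.
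\end{proof}

\subsection{Avoiding a tube}

\begin{lem}\label{lem:tube}
Let $S,S'$ be disjoint oriented spheres in a 4-manifold $Y$, with $Y\setminus(S\cup S')$ simply-connected. Let $C$ be obtained by tubing $-S$ to $S'$ along an arc. If an embedded sphere $P$ meets each of $S$ and $S'$ transversely in one positive point, then $P$ is isotopic to a sphere disjoint from $C$.
\end{lem}

\begin{proof}
Choose an arc in $P$ joining the two intersection points. Tube $-S$ to $S'$ using the normal circle bundle of $P$ over this arc. The orientations match because $P\cdot(S'-S)=0$. The resulting sphere $C'$ is disjoint from $P$.

The arcs used for $C$ and $C'$ are homotopic in the complement of $S\cup S'$, and hence isotopic. A tube along a given arc is specified by a path of oriented 2-planes in its rank 3 normal bundle, with fixed endpoints. Any two such paths are homotopic, since $\pi_1(S^2)=0$. So an ambient isotopy takes $C'$ to $C$, and it takes $P$ to the required sphere.
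\end{proof}

\section{Examples}\label{sec:ex}

\subsection{The manifolds $X_m$}

Fix $m\ge1$. Let $Y=E(2m)$, fibered with a section and a singular fiber of type $I_4$. For example, pull back a rational elliptic surface with such a fiber by a degree $2m$ map $\CP^1\to\CP^1$ branched over regular values. The manifold $Y$ is simply-connected and spin, with $b_+(Y)=4m-1$ and $b_-(Y)=20m-1$.

Let $S,P,S',P'$ be the components of the $I_4$ fiber in cyclic order, with $S$ meeting the section. The fiber class is $F=S+P+S'+P'$. Identify a regular neighborhood of $S\cup P\cup S'$ with $V$, and let $N$ be the closure of its complement. Note that $N$ contains a regular fiber.

Take two copies $N_1,N_2$ of $N$, with fiber classes $F_1,F_2$. Using the diffeomorphisms $V_j\cong V$ of Lemma~\ref{lem:middle} to glue, define
\[
X_m=N_1\cup_{L_1}M\cup_{L_2}N_2 .
\]
Since $N_j\cup V_j=Y$, we have
\begin{equation}\label{eq:sides}
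N_1\cup M=Y\setminus\nu C_2,\qquad M\cup N_2=Y\setminus\nu C_1 .
\end{equation}

\begin{lem}\label{lem:top}
\leavevmode
\begin{enumerate}
\item The manifolds $N$, $Y\setminus(S\cup S')$, $Y\setminus\nu C_j$ and $X_m$ are simply-connected.
\item There is $G\in H_2(N;\Z)$ with $G\cdot F=1$.
\item $b_+(X_m)=8m-2$ and $b_-(X_m)=40m-6$.
\item $w_2(X_m)$ is non-zero. It equals both the class $\zeta$ associated with $L_1$ and the reduction of $\Sigma_1+\Sigma_2$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) In each of the first three manifolds, the punctured section is a disc bounded by a meridian of $S$. This meridian normally generates the fundamental group in each case. Indeed, it generates $\pi_1(\partial V)$; the annulus $P\setminus(S\cup S')$ joins it to a meridian of $S'$; and it is a meridian of $C_j$. The claim for $X_m$ follows from van Kampen's theorem and \eqref{eq:sides}.

(2) Let $\Lambda=H_2(V;\Z)$, so that $H_2(N;\Z)=\Lambda^\perp$. By unimodularity it suffices to show that $\Lambda\oplus\Z F$ is primitive in $H_2(Y;\Z)$. Suppose $r+aF$ is integral, with $r\in\Lambda\otimes\Q$ and $a\in\Q$. Then $r$ lies in the dual lattice $\Lambda^*$, and $r^2=(r+aF)^2$ is even. The non-zero elements of $\Lambda^*/\Lambda\cong\Z/4$ have squares $-\frac34,-1,-\frac34$ modulo $2\Z$. So $r\in\Lambda$, and then $a\in\Z$ because $F$ is primitive.

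(3) This follows by additivity from $b_+(N)=4m-1$, $b_-(N)=20m-4$ and $b_-(M)=2$.

(4) Both sides of $L_1$ are spin by \eqref{eq:sides}, so $w_2(X_m)\in\{0,\zeta\}$. It is non-zero because $\sigma(X_m)\equiv4\pmod8$.

The class $\Sigma_1+\Sigma_2$ restricts to zero on $N_1$. In $H_2(V_2;\Z)$ we have $\Sigma_1+\Sigma_2=C_1-2(e_2+e_4)$, so modulo 2 it also restricts to zero on $Y\setminus\nu C_1$. Its reduction is therefore $0$ or $\zeta$. Now take a surface representing $e_1$ in $\#4\CPb$, intersect it with $M$, and cap off its boundary in $N_1$ and $N_2$. The resulting class of $X_m$ has intersection number $-1$ with $\Sigma_1+\Sigma_2$. So the reduction is $\zeta$.
\end{proof}

\subsection{Exotic diffeomorphisms}

The Seiberg--Witten invariant of $(Y,kF)$ is $\pm1$ for $k=2m-2$ and $0$ for $k=2m$ \cite{FS97}. For even $k$, the spin$^c$ structure $kF$ restricts to the spin structure on $V$.

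The Dirac index of this spin structure on $V$ is zero. To see this, consider the characteristic class $C_1$ on $\#4\CPb$. It has index zero and restricts to the spin structure on $V_1$. Its indices on $V_1$ and on $\nu C_1$ are both at most zero by \eqref{eq:neg}, so both vanish.

Thus $d(N,kF)=d(Y,kF)=0$, and the only solution on $V$ is an unobstructed reducible. Gluing it in identifies the moduli spaces of $N$ and $Y$, as in Step 2 of Proposition~\ref{pro:jump}. Hence
\begin{equation}\label{eq:swN}
\SW(N,(2m-2)F)=1,\qquad\SW(N,2mF)=0 .
\end{equation}
Here spin$^c$ structures on $N$ are determined by their Chern classes, since $N$ is simply-connected.

\begin{proof}[Proof of Theorem~\ref{thm:B}(2) and Theorem~\ref{thm:C}]
The twists $\tau_S$ and $\tau_{S'}$ preserve both $S$ and $S'$ as sets. So each of the three spheres
\[
P,\qquad P',\qquad\tau_S\tau_{S'}(P')
\]
meets $S$ and $S'$ transversely in one point. Their classes are $P$, $F-(S+P+S')$ and $F-P$. In each case the two intersection points have the same sign. By Lemmas~\ref{lem:middle}, \ref{lem:tube} and \ref{lem:top}(1), all three classes are represented by spheres in the complement of $C_2$, and also by spheres in the complement of $C_1$. The second homology of each complement injects into that of $Y$. By \eqref{eq:sides} we obtain $(-2)$-spheres
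\[
A_0,A_1\subset N_1\cup M,\qquad A_2\subset M\cup N_2,
\]
lying in the interiors and representing
\[
A_0=\Sigma_1,\qquad A_1=F_1-\Sigma_1,\qquad A_2=F_2-\Sigma_2 .
\]
The classes $\Sigma_1,\Sigma_2,F_1,F_2$ are mutually orthogonal, so $A_1\cdot A_2=0$. Thus $f_j=\tau_{A_j}$, $j=1,2$, satisfy conditions (i) and (ii) of Theorem~\ref{thm:comm}. Put
\[
c=\Sigma_1+\Sigma_2+(2m-2)(F_1+F_2).
\]
This class is characteristic by Lemma~\ref{lem:top}(4). We have $c^2=-4$ and $2\chi(X_m)+3\sigma(X_m)=0$, so $c\in\cC$. Since $c\cdot A_j=2$, the four classes in condition (iii) and their restrictions are as follows.
\[
\begin{array}{l|cc}
 & \text{on }N_1 & \text{on }N_2\\ \hline
c & (2m-2)F_1 & (2m-2)F_2\\
c+2A_1 & 2mF_1 & (2m-2)F_2\\
c+2A_2 & (2m-2)F_1 & 2mF_2\\
c+2A_1+2A_2 & 2mF_1 & 2mF_2
\end{array}
\]
All the restrictions have virtual dimension zero. By \eqref{eq:swN}, the product of the two Seiberg--Witten invariants is $1$ in the first row and $0$ in the others. So condition (iii) holds.

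Finally, $\tau_{A_0}\tau_{A_1}$ fixes $F_1$ and sends $c$ to $c+2F_1$. So the orbit of $c$ is infinite, and both statements follow from Theorem~\ref{thm:comm}.
\end{proof}

\subsection{Irreducibility}

The Donaldson series of $Y$ is $\exp(Q_Y/2)\sinh^{2m-2}(F)$, where $Q_Y$ is the intersection form \cite{FS97}. By the structure theorem of \cite{KM95}, the series for a class $v$ with $v\cdot F$ odd is then $\pm\exp(Q_Y/2)\cosh^{2m-2}(F)$. Taking the constant term gives
\begin{equation}\label{eq:don}
D(Y,v)=1\qquad\text{whenever }v\cdot F=1\text{ and }v^2\equiv-6m\pmod4 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:B}(1)]
The homeomorphism type follows from Lemma~\ref{lem:top} and Freedman's theorem \cite{Fre}.

We apply Theorem~\ref{thm:irr} with $Z=N_1$ and $Z'=M\cup N_2$. Both are simply-connected with $b_+=4m-1$, and $p=1-12m$. We claim that its hypotheses hold for every $w\in H^2(X_m;\Z/2)$ such that
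\begin{equation}\label{eq:good}
w\cdot F_1=w\cdot F_2=1,\qquad w^2\equiv1\pmod4 .
\end{equation}
Since $\zeta=w_2(X_m)$, we have $w\cdot\zeta=w\cdot w=1$. So $w|_{L_1}\neq0$, which gives (i). Condition (iii) is Lemma~\ref{lem:top}(2).

For (ii), each of $Z$ and $Z'$ is the complement in $Y$ of a simply-connected negative definite piece $U$, namely $V$ or $\nu C_1$. Since $H^3(U,\partial U;\Z/2)=0$, the restriction of $w$ extends to a class $v$ on $Y$, and $v\cdot F=1$. The square $v^2$ is even because $Y$ is spin. By Lemma~\ref{lem:zeta} we may choose the extension so that $v^2\equiv-6m\pmod4$. Now \eqref{eq:don} and Lemma~\ref{lem:count} give (ii).

Suppose that $X_m=X'\#X''$, with neither summand a homotopy sphere. Then $H^2(X_m;\Z/2)=H'\oplus H''$ is an orthogonal sum of two non-zero non-degenerate subspaces. As $b_2(X_m)\ge40$, we may assume $\dim H'\ge20$. It remains to find $w$ satisfying \eqref{eq:good} with both components non-zero.

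Let $I$ be the span of $F_1,F_2,\zeta$. It is totally isotropic. Pairing with the two copies of $G$ shows that these three classes are independent. So the conditions
\[
w\cdot F_1=w\cdot F_2=w\cdot\zeta=1
\]
define a coset of $I^\perp$. If this coset lay in $H'$, we would have $I^\perp\subset H'$ and so $H''\subset I$. This is impossible, since $H''$ is non-zero and non-degenerate. Choose $w_0$ in the coset with non-zero component in $H''$. Its square is odd, because $w_0\cdot\zeta=1$.

On $J=H'\cap I^\perp$, the function
\[
x\mapsto\tfrac12\bigl((w_0+x)^2-w_0^2\bigr)\in\Z/2
\]
is a quadratic refinement of the intersection form. That form is non-zero on $J$, since $J$ has codimension at most 3 in $H'$. So the function takes each value on at least a quarter of $J$, and $\dim J\ge17$. We can therefore choose $x\in J$ such that $w=w_0+x$ has $w^2\equiv1\pmod4$ and a non-zero component in $H'$. This $w$ satisfies \eqref{eq:good} and is non-zero on both summands, contradicting Theorem~\ref{thm:irr}.
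\end{proof}

Theorem~\ref{thm:A} follows from Theorem~\ref{thm:B}.

\end{document}
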